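\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{{\rm vol}}

\title{Some colorings of the integers with very few monochromatic sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We color $\{1,\dots,N\}$ with $\exp(O((\log N)^{2/3}(\log\log N)^{1/3}))$ colors so that only
$o(N)$ integers are sums of two distinct integers of the same color. Together with known bounds in
Roth's theorem, this shows that the threshold asked for in Problem 25 of Green's list has the form
$\exp((\log N)^{\Theta(1)})$. The coloring also replaces the factor $n^{O(1/\log\log n)}$ by
$\exp((\log n)^{2/3+o(1)})$ in two results about graphs: the bound of Fox and Loh for the
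Erd\H{o}s--Rothschild problem on books, and the construction by Alon, Moitra and Sudakov of nearly
complete graphs that split into large induced matchings. A greedy covering step in the proof resembles the
support-increment argument that Croot used to study lower level-sets of convolutions.
\end{abstract}

\section{Introduction}

When the integers $1,\dots,N$ are colored with a bounded number of colors, almost every even number
up to $N$ is a sum of two distinct integers of the same color. This was proved by Erd\H{o}s,
S\'ark\"ozy and S\'os \cite{ess}, in answer to a question of Roth. With $N$ colors there need be no
such sums at all, and it is natural to ask where the change takes place. Problem 25 of Green's list
\cite{green} asks for which $k$ every $k$-coloring of $\{1,\dots,N\}$ has at least $N/10$
monochromatic sums. The comments there record that this holds for $k\ll\log\log N$ and can fail for
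$k\gg N/\log N$. We will show that the threshold is quasi-polynomial in the sense that its logarithm
lies between two fixed powers of $\log N$, both less than $1$.

We first fix some notation. Write $[N]=\{1,\dots,N\}$. For a coloring $\chi$ of $[N]$ let
$$
\Sigma(\chi)\ :=\ \{a+b\ :\ a,b\in[N],\ a\neq b,\ \chi(a)=\chi(b)\}.
$$
Let $r_3(N)$ be the size of the largest subset of $[N]$ with no non-trivial three-term arithmetic
progression. Logarithms are natural unless a base is shown, and for $N\geq3$ and $0<\eps\leq1/2$ we put
$$
\Phi(N,\eps)\ :=\ (\log N)^{2/3}\left(\log\frac{\log N}{\eps}\right)^{1/3}.
$$

Our main result is the following.

\begin{theorem}\label{main_theorem}
Suppose that $N\geq3$ and $0<\eps\leq1/2$. Then there is a coloring $\chi$ of $[N]$ with at most
$e^{50\Phi(N,\eps)}$ colors such that $|\Sigma(\chi)|\leq\eps N$.
\end{theorem}

\noindent{\bf Note:} If $A_1,\dots,A_k$ are the color classes, then the complement of $\Sigma(\chi)$ is
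the lower level-set $\{x:\sum_i1_{A_i}*1_{A_i}(x)\leq1\}$. For fixed $\eps$, the sum of convolutions here
has mean value $N^{1-o(1)}$ on $[2N]$, and yet it exceeds $1$ at no more than $\eps N$ places.
\bigskip

The general shape of this bound cannot be improved. That follows from a simple observation, for which
we claim no novelty.

\begin{theorem}\label{lower_theorem}
If $\chi$ is a coloring of $[N]$ with $k$ colors, then
$$
|\Sigma(\chi)|\ \geq\ \max\big(N-k\,r_3(N),\ N/k-1\big).
$$
\end{theorem}

Bloom and Sisask \cite{bloom}, refining the work of Kelley and Meka \cite{kelley}, proved that
$r_3(N)\leq N\exp(-c(\log N)^{1/9})$ for an absolute constant $c>0$. Using this in Theorem
\ref{lower_theorem}, and taking $\eps=1/11$ in Theorem \ref{main_theorem}, we locate the threshold in
Green's problem.

\begin{corollary}\label{threshold_corollary}
Let $k_0(N)$ be the least $k$ for which some $k$-coloring $\chi$ of $[N]$ has $|\Sigma(\chi)|<N/10$.
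There are absolute constants $c,C>0$ such that for all large $N$,
$$
\exp\big(c(\log N)^{1/9}\big)\ \leq\ k_0(N)\ \leq\ \exp\big(C(\log N)^{2/3}(\log\log N)^{1/3}\big).
$$
\end{corollary}

We do not determine the exponent of $\log N$. Any better bound for $r_3(N)$ raises the left side. In the
other direction, an exponent below $1/2$ on the right would improve on Behrend's construction
\cite{behrend} of progression-free sets.

Our remaining results concern graphs, and they use the following notion.
\bigskip

\noindent{\bf Definition.} A set of vertex-disjoint edges in a graph is an {\it induced matching} if the
graph has no other edge between two of the vertices that they cover.
\bigskip

Ruzsa and Szemer\'edi \cite{rs} built graphs on $n$ vertices, of edge density $n^{-o(1)}$, that split
into $O(n)$ induced matchings. Alon, Moitra and Sudakov \cite{ams} showed that the edge density can be
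$1-o(1)$ if one allows $n^{1+O(1/\log\log n)}$ induced matchings. They also showed that, for small fixed
$\delta$, one can use $n^{1+O(1/\log(1/\delta))}$ induced matchings and miss only $n^{2-\delta}$ edges.
These are the best bounds that we know of, and the next theorem improves both.

\begin{theorem}\label{matching_theorem}
There is an absolute constant $C$ with the following property. For $n\geq3$ and $0<\eps\leq1/2$ there is
a graph on $n$ vertices, with at least $\binom n2-\eps n^2$ edges, whose edges can be partitioned into at
most $n\,e^{C\Phi(n,\eps)}$ induced matchings.
\end{theorem}

Taking $\eps=1/\log n$ gives $n\exp((\log n)^{2/3+o(1)})$ matchings, and taking $\eps=n^{-\delta}$ gives
$n^{1+O(\delta^{1/3})}$. The second choice bears on the shared-channel problem of Birk, Linial and Meshulam
\cite{blm}, in which a complete graph must be divided among several channels. For $s$ channels the
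trade-off in \cite{ams} leads to the exponent $1+O(1/\log s)$, whereas ours gives the following.

\begin{corollary}\label{channel_corollary}
If $n$ is large in terms of $s$, then $K_n$ is an edge-disjoint union of $s$ graphs, each of which splits
into at most $n^{1+O(s^{-1/3})}$ induced matchings. The implied constant is absolute.
\end{corollary}

Erd\H{o}s and Rothschild asked for the largest $h=h(n,c)$ such that every graph with $n$ vertices and at
least $cn^2$ edges, each lying in a triangle, has an edge lying in $h$ triangles. Fox and Loh
\cite{foxloh} proved that $h(n,c)\leq n^{O(1/\log\log n)}$ for fixed $c<1/4$, and we know of no later
improvement. The value $1/4$ is critical, since $h(n,c)$ is linear in $n$ when $c>1/4$ (see
\cite{foxloh}). Our last theorem gives $h(n,c)\leq\exp((\log n)^{2/3+o(1)})$ for every fixed $c<1/4$.

\begin{theorem}\label{book_theorem}
There is an absolute constant $C$ with the following property. For $n\geq3$ and $0<\eps\leq1/2$ there is
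a graph with $n$ vertices and at least $(1/4-\eps)n^2$ edges in which every edge lies in at least one
triangle and in at most $e^{C\Phi(n,\eps)}$ triangles.
\end{theorem}

The proofs draw on several earlier ideas. Like Behrend \cite{behrend}, we view integers as lattice points
in $\R^D$ and use the fact that midpoints fall deep inside a ball. That the deep points form a set of
small measure is the principle behind Ruzsa's niveau sets \cite{ruzsa} and the constructions of
\cite{foxloh} and \cite{ams}. The passage to induced matchings by reflection, and from these to books by
blowing up, also follows \cite{foxloh} and \cite{ams}.

Those two papers use concentration of distances at a single scale, which forces the side of the lattice
cube to be at most a small power of $D$. This is the source of the exponent $1/\log\log n$. The new step
here is to give every dyadic scale its own family of balls, in such a way that all the color classes share
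one small set of deep points. The side of the cube can then be exponentially large in a power of $D$.

We select the balls by a greedy iteration like the one in Croot's paper \cite[Lemma 4]{croot}, which keeps adjoining members
of a family of sets for as long as doing so enlarges their union substantially. The selection resembles
Rogers's economical coverings \cite{rogers}. Our way of keeping the balls apart is that of the padded
decompositions in metric Ramsey theory \cite{blmn,mendel}.

Section \ref{future_section} contains two conjectures, and section \ref{auxiliary_section} three
elementary lemmas. The greedy covering lemma and its geometric consequences are in section
\ref{key_section}. The theorems are proved in section \ref{proofs_section}.

\section{Future directions}\label{future_section}

The coloring in Theorem \ref{main_theorem} has two costs. One is $e^{O(D)}$, and it is paid once. The
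other is about $e^{\sqrt D}$, and it is paid at each of about $(\log N)/D$ scales. Balancing them gives
the exponent $2/3$. The second cost comes from the way the volume of a ball grows under a small
enlargement. We see no way to avoid it, and this suggests the following.
\bigskip

\noindent{\bf Conjecture 1.} We have $\log k_0(N)=(\log N)^{2/3+o(1)}$.
\bigskip

By Behrend's construction, Theorem \ref{lower_theorem} can never give an exponent above $1/2$. A proof
would therefore have to use the fact that all of the classes have their sums in the same small set.

For graphs we have no counterpart of Theorem \ref{lower_theorem}. The lower bound for $h(n,c)$ that comes
from Fox's form of the triangle removal lemma \cite{fox} is only $2^{\Omega(\log^*n)}$. Corollary
\ref{threshold_corollary} makes it tempting to guess that the truth is much larger.
\bigskip

\noindent{\bf Conjecture 2.} There is an absolute constant $\gamma>0$ such that for every fixed $c>0$ and
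all large $n$ we have $h(n,c)\geq\exp((\log n)^{\gamma})$.

\section{Some auxiliary lemmas}\label{auxiliary_section}

From now on $\|\cdot\|$ is the Euclidean norm on $\R^D$, and $\vol$ is Lebesgue measure.

\begin{lemma}\label{ball_lemma}
Suppose that $r>0$ and $0<\rho\leq1$, and put $R=r/\rho$. Let $B$, $B^+$ and $B^-$ be the closed balls
about the origin in $\R^D$ of radii $R$, $R+r$ and $(R^2-r^2/16)^{1/2}$, respectively. Then
$$
\frac{\vol(B^+)}{\vol(B)}\ \leq\ e^{\rho D},\qquad
\frac{\vol(B^-)}{\vol(B)}\ \leq\ e^{-\rho^2D/32}.
$$
Moreover, if $a,b\in c+B$ and $\|a-b\|\geq r/2$, then $(a+b)/2\in c+B^-$.
\end{lemma}

\noindent{\bf Proof of the lemma.} The two ratios equal $(1+\rho)^D$ and $(1-\rho^2/16)^{D/2}$, so the
bounds follow from $1+x\leq e^x$. The parallelogram law gives
$$
\Big\|\frac{a+b}2-c\Big\|^2\ =\ \frac{\|a-c\|^2+\|b-c\|^2}2-\frac{\|a-b\|^2}4\ \leq\ R^2-\frac{r^2}{16},
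$$
which is the last assertion.\hfill$\blacksquare$
\bigskip

\begin{lemma}\label{lattice_lemma}
Every finite set $Q\subseteq\Z^D$ has a coloring with at most $10^D$ colors in which any two distinct
points of the same color are congruent modulo $2$ in every coordinate and are more than $\sqrt D$ apart.
\end{lemma}

\noindent{\bf Proof of the lemma.} The number of $u\in\Z^D$ with $\|u\|^2\leq D$ is at most
$$
\sum_{u\in\Z^D}e^{D-\|u\|^2}\ =\ \Big(e\sum_{j\in\Z}e^{-j^2}\Big)^D\ \leq\ (1.78e)^D\ <\ 5^D.
$$
So the graph that joins distinct points of $Q$ at distance at most $\sqrt D$ has maximum degree less than
$5^D$, and it has a proper coloring with $5^D$ colors. Refine this coloring according to the $2^D$ residue
classes modulo $2$.\hfill$\blacksquare$
\bigskip

\begin{lemma}\label{isolation_lemma}
Suppose that $T_i\subseteq T_i^+$, for $i\in[m]$, are finite sets, and that $K$ is a positive integer. Let
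$U=\bigcup_iT_i$, and for each $x\in U$ fix an index $i(x)$ with $x\in T_{i(x)}$. Then there is a map
$\kappa:[m]\to[K]$ such that all but at most $K^{-1}\sum_i|T_i^+|$ of the points $x\in U$ satisfy
\begin{equation}\label{isolated}
x\in T_j^+\ \mbox{ and }\ \kappa(j)=\kappa(i(x))\quad\Longrightarrow\quad j=i(x).
\end{equation}
\end{lemma}

\noindent{\bf Proof of the lemma.} Choose the values of $\kappa$ independently and uniformly at random. A
point $x$ violates (\ref{isolated}) with probability at most $K^{-1}|\{j:x\in T_j^+\}|$. Summing over
$x\in U$ shows that the expected number of violations is at most $K^{-1}\sum_j|T_j^+|$.\hfill$\blacksquare$

\section{The key lemma and its proof}\label{key_section}

We are given a family of sets, possibly infinite, and each member carries a cost. The lemma produces a
subfamily of small total cost whose union nearly contains {\it every} member.

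\begin{lemma}\label{key_lemma}
Suppose that $W$ is a finite set, that $(T_c)_{c\in{\cal C}}$ is a family of subsets of $W$, and that
$\omega:{\cal C}\to[0,\infty)$. Then there are $c_1,\dots,c_m\in{\cal C}$, with $m\geq0$, such that the
union $U=T_{c_1}\cup\dots\cup T_{c_m}$ satisfies
\begin{equation}\label{budget}
\omega(c_1)+\dots+\omega(c_m)\ \leq\ |U|
\end{equation}
and
\begin{equation}\label{envelope}
|T_c\setminus U|\ \leq\ \omega(c)\quad\mbox{for every }c\in{\cal C}.
\end{equation}
\end{lemma}

To see the connection with \cite{croot}, let $W$ be a group of order $N$, let the $T_c$ be the sets whose
indicator functions are close to a given $1_A$ in some norm, and let $\omega$ be the constant $\delta N$.
Then $m\leq1/\delta$. If $m\geq1$, the average $f$ of the $m$ chosen indicators is again close to $1_A$,
and $1_U\leq\delta^{-1}f$. Now (\ref{envelope}) yields Croot's pointwise bound
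$1_T*1_{T'}\leq\delta^{-2}f*f+2\delta N$ for all members $T,T'$ of the family.

We will instead take the family of all translates of one set, and let the cost of a translate be a
combination of two convolutions. Because (\ref{envelope}) holds for every translate, we can integrate it.

\begin{corollary}\label{cover_corollary}
Suppose that $W\subseteq Q$ are finite non-empty subsets of $\R^D$, and that $B,B^+,B^-$ are bounded Borel
sets of positive volume. Then there are $c_1,\dots,c_m\in\R^D$ such that
\begin{eqnarray}
\Big|W\setminus\bigcup_i(c_i+B)\Big|&\leq&|W|/8,\label{cover1}\\
\sum_i|W\cap(c_i+B^+)|&\leq&16\,\frac{\vol(B^+)}{\vol(B)}\,|W|,\label{cover2}\\
\sum_i|Q\cap(c_i+B^-)|&\leq&16\,\frac{\vol(B^-)}{\vol(B)}\,|Q|.\label{cover3}
\end{eqnarray}
\end{corollary}

\noindent{\bf Proof of the Corollary.} Apply Lemma \ref{key_lemma} with ${\cal C}=\R^D$, with
$T_c=W\cap(c+B)$, and with
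$$
\omega(c)\ :=\ \frac{\vol(B)}{16}\left(\frac{|W\cap(c+B^+)|}{\vol(B^+)}
+\frac{|W|}{|Q|}\cdot\frac{|Q\cap(c+B^-)|}{\vol(B^-)}\right).
$$
By (\ref{budget}) the total cost is at most $|W|$. Keeping only the first term of $\omega$ gives
(\ref{cover2}), and keeping only the second gives (\ref{cover3}).

For any finite set $X$ and Borel set $E$ we have $\int|X\cap(c+E)|\,dc=|X|\vol(E)$. Integrating
(\ref{envelope}) over $c\in\R^D$ therefore gives
$$
|W\setminus U|\,\vol(B)\ \leq\ \int\omega(c)\,dc\ =\ \frac{\vol(B)}{16}\cdot2|W|,
$$
which is (\ref{cover1}).\hfill$\blacksquare$
\bigskip

For the balls of Lemma \ref{ball_lemma}, the three inequalities have separate uses. The first says that the
balls cover most of $W$. The second says that few colors are needed to tell nearby balls apart. The third
says that the deep parts of all the balls, of every color, occupy little of $Q$. Together they dispose of
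all pairs of points at one scale of distance.

\begin{corollary}\label{scale_corollary}
Suppose that $Q\subseteq\R^D$ has $N\geq1$ points, that $r>0$, and that $0<\rho\leq1$. Put
$\ell=1+\log_2N$. Then there are a coloring of $Q$ with at most $65\ell e^{\rho D}$ colors and a set
$M\subseteq Q$ with
$$
|M|\ \leq\ 16\ell e^{-\rho^2D/32}N
$$
such that the following holds. If $a,b\in Q$ have the same color, $r/2\leq\|a-b\|\leq r$, and
$(a+b)/2\in Q$, then $(a+b)/2\in M$.
\end{corollary}

\noindent{\bf Proof of the Corollary.} Let $B,B^+,B^-$ be as in Lemma \ref{ball_lemma}, and put
$K=\lceil64e^{\rho D}\rceil\leq65e^{\rho D}$. We color $Q$ in rounds, using $K$ new colors in each round.
Initially $M$ is empty.

Let $W\neq\emptyset$ be the set of points still uncolored at the start of a round, and take
$c_1,\dots,c_m$ from Corollary \ref{cover_corollary}. Add the points of $Q\cap\bigcup_i(c_i+B^-)$ to $M$.
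By (\ref{cover3}) there are at most $16e^{-\rho^2D/32}N$ of them.

Next apply Lemma \ref{isolation_lemma} with $T_i=W\cap(c_i+B)$ and $T_i^+=W\cap(c_i+B^+)$. Give the color
$\kappa(i(x))$ to each $x\in\bigcup_iT_i$ that satisfies (\ref{isolated}). By (\ref{cover1}) and
(\ref{cover2}), the number of points of $W$ left uncolored is at most
$$
\frac{|W|}8+\frac{16e^{\rho D}|W|}K\ <\ \frac{|W|}2.
$$
So every point has been colored after at most $\ell$ rounds. This gives the bounds on $|M|$ and on the
number of colors.

Now let $a,b$ be as in the statement. They were colored in the same round, and in that round
$\kappa(i(a))=\kappa(i(b))$. Since $b\in c_{i(b)}+B$ and $\|a-b\|\leq r$, we have $a\in T^+_{i(b)}$. As $a$
satisfies (\ref{isolated}), it follows that $i(a)=i(b)$. Thus $a$ and $b$ both lie in $c_{i(a)}+B$. By
Lemma \ref{ball_lemma} their midpoint lies in $c_{i(a)}+B^-$, and so it belongs to $M$.\hfill$\blacksquare$

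\subsection{Proof of Lemma \ref{key_lemma}}

We build sets $U_0\subseteq U_1\subseteq\cdots$ as follows.

\begin{enumerate}
\item Begin with $j=0$ and $U_0=\emptyset$.

\item If $|T_c\setminus U_j|\leq\omega(c)$ for all $c\in{\cal C}$, put $m=j$ and $U=U_j$, and STOP.

\item If not, choose $c_{j+1}$ with $|T_{c_{j+1}}\setminus U_j|>\omega(c_{j+1})$, and put
$U_{j+1}=U_j\cup T_{c_{j+1}}$.

\item Increase $j$ by one and return to step 2.
\end{enumerate}

Since $\omega\geq0$, each use of step 3 adds at least one point of the finite set $W$. The process
therefore stops, and the stopping condition is (\ref{envelope}). Summing the inequalities
$\omega(c_{j+1})<|U_{j+1}|-|U_j|$ over $0\leq j<m$ gives (\ref{budget}).

\section{Proof of main theorems}\label{proofs_section}

\subsection{Proof of Theorem \ref{main_theorem}}

Put $L=\log N$ and $t=\log(L/\eps)$, so that $\Phi:=\Phi(N,\eps)=L^{2/3}t^{1/3}$ and
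$t\geq\max(\log2,\log L)$. If $\Phi\geq L/10$, we give every integer its own color. So assume that
$\Phi<L/10$. Since $t=\Phi^3/L^2$, this implies $\Phi>100t$ and $L>1000t>600$. Define
$$
D=\lceil\Phi\rceil,\qquad q=\lceil N^{1/D}\rceil,\qquad J=\lceil\log_2q\rceil,\qquad \rho=\sqrt{96t/D}.
$$
Then $100t\leq D\leq L$, and in particular $\rho\leq1$. Also $2\leq q\leq2N^{1/D}$, whence
$$
1\ \leq\ J\ \leq\ 2+\frac L{D\log2}\ \leq\ \frac{4L}D.
$$

For $a\in[N]$ let $v(a)\in\{0,\dots,q-1\}^D$ be the vector of base-$q$ digits of $a-1$, and let
$Q=v([N])$. Thus $|Q|=N$, and $Q$ has diameter less than $2^J\sqrt D$. Let $\chi_0$ be the coloring of $Q$
given by Lemma \ref{lattice_lemma}. For $j=1,\dots,J$, let $\chi_j$ and $M_j$ be the coloring and the set
given by Corollary \ref{scale_corollary} with $r=2^j\sqrt D$. Our coloring of $[N]$ is
$$
\chi(a)\ :=\ \big(\chi_0(v(a)),\ \chi_1(v(a)),\ \dots,\ \chi_J(v(a))\big).
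$$

Suppose that $a\neq b$ and $\chi(a)=\chi(b)$. By the choice of $\chi_0$, the point $(v(a)+v(b))/2$ has
integer coordinates, and they lie between $0$ and $q-1$. They are therefore the digits of $(a+b)/2-1$. So
$a+b$ is even, and
$$
\frac{v(a)+v(b)}2\ =\ v\Big(\frac{a+b}2\Big)\ \in\ Q.
$$
Again by the choice of $\chi_0$ we have $\|v(a)-v(b)\|>\sqrt D$. Hence there is some $j\in[J]$ with
$$
2^{j-1}\sqrt D\ \leq\ \|v(a)-v(b)\|\ \leq\ 2^j\sqrt D,
$$
and for this $j$ we have $v((a+b)/2)\in M_j$.

It follows that $x\mapsto v(x/2)$ is an injection from $\Sigma(\chi)$ into $M_1\cup\dots\cup M_J$. We have
$\ell=1+\log_2N\leq2L$, $J\leq4L$, and $e^{-\rho^2D/32}=e^{-3t}=\eps^3/L^3$. Therefore
$$
|\Sigma(\chi)|\ \leq\ 4L\cdot32L\cdot\frac{\eps^3}{L^3}\,N\ =\ \frac{128\eps^3}L\,N\ \leq\ \eps N.
$$

It remains to bound the number $k$ of colors. We have $\rho D\leq10\sqrt{tD}$ and
$\log(65\ell)\leq2\log L\leq2t\leq\sqrt{tD}$. Hence
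$$
\log k\ \leq\ D\log10+J\big(\rho D+\log(65\ell)\big)\ \leq\ D\log10+44L\sqrt{t/D}.
$$
Here $D\leq2\Phi$ and $L\sqrt{t/D}\leq L\sqrt{t/\Phi}=\Phi$. So $\log k\leq50\Phi$, as required.

\subsection{Proof of Theorem \ref{lower_theorem}}

Let $E$ be the set of $x\in[N]$ with $2x\notin\Sigma(\chi)$. If $a,x,b$ is a non-trivial monochromatic
progression, then $2x=a+b\in\Sigma(\chi)$. So each color class meets $E$ in a progression-free set, and
$|E|\leq k\,r_3(N)$. This gives $|\Sigma(\chi)|\geq N-|E|\geq N-k\,r_3(N)$.

For the other bound, take a class with at least $N/k$ elements and add its least element to each of the
others.

\subsection{Proof of Theorem \ref{matching_theorem}}

We begin with a bipartite version, which will be used again for Theorem \ref{book_theorem}.

\begin{lemma}\label{bipartite_lemma}
Suppose that $m\geq2$ and $0<\eta\leq1/2$. There is a bipartite graph with two parts of size $m$ and at
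least $(1-2\eta)m^2$ edges, whose edges can be partitioned into at most $2m\,e^{50\Phi(2m,\eta)}$ induced
matchings.
\end{lemma}

\noindent{\bf Proof of the lemma.} Let $\chi$ be the coloring of $[2m]$ given by Theorem
\ref{main_theorem} with $\eps=\eta$. Take two copies of $[m]$ as the parts. For $u$ in the first and $w$ in
the second, put $x(u,w)=w-u+m\in[2m]$. Join $u$ to $w$ if $2x(u,w)\notin\Sigma(\chi)$. Each value of $x$
arises from at most $m$ pairs, so at most $m|\Sigma(\chi)|\leq2\eta m^2$ pairs are not joined.

Classify the edges $(u,w)$ by the sum $u+w$ and the color $\chi(x(u,w))$. The number of classes is within
the stated bound. Let $(u,w)$ and $(u',w')$ be distinct edges of one class. Since $u+w=u'+w'$, we have
$u\neq u'$, $w\neq w'$ and $x(u,w)\neq x(u',w')$. The same equation gives
$$
2x(u,w')\ =\ 2x(u',w)\ =\ x(u,w)+x(u',w').
$$
The right side is a sum of two distinct integers of the same color, so it lies in $\Sigma(\chi)$. Thus
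neither $(u,w')$ nor $(u',w)$ is an edge, and each class is an induced matching.\hfill$\blacksquare$
\bigskip

We prove Theorems \ref{matching_theorem} and \ref{book_theorem} with $C=1000$. Put $\Phi=\Phi(n,\eps)$ and
$\eta=\eps/8$. If $\Phi\geq(\log n)/1000$, then $e^{C\Phi}\geq n$, and the complete graph satisfies both
theorems. So assume that $\Phi<(\log n)/1000$. The identity $\log((\log n)/\eps)=\Phi^3/(\log n)^2$ then
gives
\begin{equation}\label{slack}
\Big(\frac{\log n}{\eps}\Big)^{100}\ \leq\ e^{\Phi}\ \leq\ n^{1/1000}.
\end{equation}
We also have $\Phi(2m,\eta)\leq\Phi(n,\eta)\leq2\Phi$ whenever $2\leq m\leq n/2$. For such $m$, Lemma
\ref{bipartite_lemma} uses at most $2me^{100\Phi}$ matchings.

Let $s=\lceil4/\eps\rceil$ and $m=\lceil n/s\rceil$. By (\ref{slack}) we have $2\leq m\leq n/2$ and
$n\leq sm\leq2n$. Take $s$ blocks of $m$ vertices, with no edges inside any block, and place a copy of the
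graph from Lemma \ref{bipartite_lemma} between each pair of blocks. The induced matchings in these copies
are still induced in the whole graph. The number of missing edges is at most
$$
\frac{sm^2}2+\binom s2\,2\eta m^2\ \leq\ \frac{2n^2}s+4\eta n^2\ \leq\ \eps n^2.
$$
By (\ref{slack}), the number of matchings is at most
$$
\binom s2\,2me^{100\Phi}\ \leq\ 2sn\,e^{100\Phi}\ \leq\ n\,e^{101\Phi}.
$$
Deleting $sm-n$ vertices increases neither number, and this proves the theorem.
\bigskip

\noindent{\bf Proof of Corollary \ref{channel_corollary}.} Take the graph of Theorem
\ref{matching_theorem} with $\eps=n^{-3/s}$. When $n$ is large in terms of $s$ we have
$\Phi(n,\eps)=O(s^{-1/3}\log n)$. Place $s$ copies of this graph on the vertices of $K_n$, using independent
random labelings. A given edge is absent from a given copy with probability at most $3\eps$. So the expected
number of edges absent from all the copies is at most $n^2(3\eps)^s=3^s/n<1$, and some choice of copies
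covers $K_n$.

Assign each edge to one copy that contains it, and delete it from the others. When edges are deleted from a
graph, what remains of an induced matching is still an induced matching.\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{book_theorem}}

We keep $\Phi$, $\eta$ and (\ref{slack}) from the preceding proof, and now put
$$
b=\big\lceil e^{100\Phi}/\eta\big\rceil,\qquad m=\Big\lfloor\frac n{2(1+\eta)b}\Big\rfloor.
$$
By (\ref{slack}) we have $b/\eta\leq e^{101\Phi}\leq n^{0.101}$. Hence $2\leq m\leq n/2$, and
$$
bm\ \geq\ (1-\eta)n/2-b\ \geq\ (1-2\eta)n/2.
$$

Let $\Gamma$ be the graph from Lemma \ref{bipartite_lemma}. Its edges are partitioned into induced matchings
$I_1,\dots,I_p$, where $p\leq2me^{100\Phi}\leq2\eta bm$. Replace each vertex of $\Gamma$ by $b$ copies, and
each edge by the complete bipartite graph between the copies of its ends. For each $i$ add a vertex $z_i$,
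joined to all copies of the vertices covered by $I_i$. This uses at most $2(1+\eta)bm\leq n$ vertices, and
we add isolated vertices to make exactly $n$. The number of edges is at least
$$
(1-2\eta)(bm)^2\ \geq\ (1-2\eta)^3n^2/4\ \geq\ (1/4-\eps)n^2.
$$

Since $\Gamma$ is bipartite and the $z_i$ are pairwise non-adjacent, every triangle consists of some $z_i$
together with copies of the two ends of an edge of $\Gamma$. Both ends are covered by $I_i$, and $I_i$ is
induced, so this edge belongs to $I_i$. Conversely, every triple of this kind is a triangle.

It follows that a copy of an edge of $\Gamma$ lies in exactly one triangle. An edge from $z_i$ to a copy of
$u$ lies in exactly $b$ triangles, one for each copy of the partner of $u$ in $I_i$. As
$b\leq e^{101\Phi}$, the proof is complete.

\section{Acknowledgments}

This paper owes its graph-theoretic setting to
\cite{foxloh} and \cite{ams}. The other borrowed ideas are credited in the introduction.

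\end{document}
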